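\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\OP}{O_{\mathbf P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Sparse matrices:\\ the characteristic polynomial up to the spectral edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A_n$ be an $n\times n$ matrix with independent $\mathrm{Bernoulli}(d/n)$ entries, $d>1$. Coste proved that $\det(I-zA_n)$ converges to a Poisson infinite product on compact subsets of the disk of radius $d^{-1/2}$. We extend this approximation to the disk of radius $d^{-1/2}(1-C\sqrt{\log n/n})$: once the Perron zero is removed, the two functions can be coupled so that the logarithm of their ratio goes to zero in the Hardy norm of that disk. The radius is optimal up to the value of $C$. Indeed, we show that with high probability
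\[c\sqrt{\log n/n}\le|\lambda_2(A_n)|-\sqrt d\le C\sqrt{\log n/n}.\]
In particular, sparse Erd\H{o}s--R\'enyi digraphs violate the exact Ramanujan bound $|\lambda_2|\le\sqrt d$ with probability going to one. The results extend to growing degrees up to $n/2$, with a Gaussian limiting function.
\end{abstract}

\section{Introduction}

Consider the adjacency matrix $A_n$ of a directed Erd\H{o}s--R\'enyi graph with mean degree $d>1$, loops allowed. Its $n^2$ entries are independent $\mathrm{Bernoulli}(d/n)$ variables. We order its eigenvalues so that $\lambda_1\ge|\lambda_2|\ge\dots\ge|\lambda_n|$, and we set
\[q_n(z)=\det(I-zA_n)=\prod_{i=1}^n(1-z\lambda_i).\]
Coste \cite{coste} showed that $q_n$ converges in law, on compact subsets of $D(0,d^{-1/2})$, to an explicit random analytic function $F$ whose only zero is $1/d$. This gives $|\lambda_2|\le\sqrt d+o_{\mathbf P}(1)$, a bound first obtained in \cite{bcn}. The matching lower bound was proved recently by Coste and Zhu \cite{cz}, using the limiting spectral law of Sah, Sahasrabudhe and Sawhney \cite{sss}.

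These results locate the edge of the spectrum to first order. They leave open how close to the circle $|z|=d^{-1/2}$ the function $F$ still describes $q_n$, and at which distance from $\sqrt d$, and on which side, $|\lambda_2|$ lies. In this paper we answer both questions. The relevant scale is
\[\eta_n=\sqrt{\frac{\log n}{n}}.\]
The approximation by $F$ holds up to a large multiple of $\eta_n$ from the circle. It fails at a small multiple of $\eta_n$, where $q_n$ already has polynomially many zeros. This is the scale found for Ginibre matrices, although the rows of $A_n$ contain a bounded number of nonzero entries on average.

The usual obstruction at bounded degree is the presence of rare dense subgraphs, which make the moments of long traces explode. We avoid it by multiplying the determinant by an approximate inverse, from which all the monomials with a large coefficient have been deleted. The product can be studied through its first four moments. This gives access to traces of length $\sqrt{n\log n}$, whereas the high-trace method works with lengths of logarithmic order.

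\section{Results in the sparse regime}

In this section $d>1$ is fixed. Throughout the paper, \emph{whp} means with probability going to $1$, and
\begin{equation}\label{eq:W}
\sigma=\sqrt{d(1-d/n)},\qquad W=\frac{A_n-\E A_n}{\sigma},\qquad t_k=\tr(W^k).
\end{equation}

\subsection{Convergence of the secular polynomials}

We first recall the limiting object of \cite{coste}.

\begin{definition}
Let $Y_\ell\sim\mathrm{Poi}(d^\ell/\ell)$, $\ell\ge1$, be independent and let $X_k=\sum_{\ell|k}\ell Y_\ell$. We set
\begin{equation}\label{eq:F}
F(z)=(1-dz)\exp\Big(-\sum_{k\ge1}(X_k-d^k)\frac{z^k}{k}\Big).
\end{equation}
\end{definition}

Since $\E(X_k-d^k)^2=O(kd^k)$, the series converges almost surely on $D(0,d^{-1/2})$. Near the origin, $F(z)=\prod_\ell(1-z^\ell)^{Y_\ell}$. The only result of \cite{coste} that we use is its Theorem 2.2: for every fixed $k$,
\begin{equation}\label{eq:coste}
(\tr A_n,\dots,\tr A_n^k)\xrightarrow[n\to\infty]{\mathrm{law}}(X_1,\dots,X_k).
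\end{equation}
Our first theorem treats $o(\sqrt n)$ traces at once.

\begin{theorem}[trace asymptotics]\label{thm:traces}
Let $K_1=o(\sqrt n)$ and $x_k=(X_k-d^k)/\sigma^k$. There are couplings of $A_n$ and $(Y_\ell)$ such that
\begin{equation}\label{eq:traces}
\sum_{k\le K_1}\frac{(t_k-x_k)^2}{k^2}\to0\quad\text{in probability}.
\end{equation}
\end{theorem}

Here is our main result.

\begin{theorem}[convergence up to the edge]\label{thm:main}
Let $d>1$. There are constants $0<c<C$ with the following properties.
\begin{enumerate}[(i)]
\item Let $\rho_n=d^{-1/2}(1-C\eta_n)$. There are couplings of $A_n$ and $F$ such that, whp,
\begin{equation}\label{eq:main}
\frac{q_n(z)}{1-\lambda_1z}=\frac{F(z)}{1-dz}\,\e^{h_n(z)}\qquad\text{for all }|z|\le\rho_n,
\end{equation}
where $h_n$ is analytic. Moreover, in probability,
\[\lambda_1\to d\qquad\text{and}\qquad\int_0^{2\pi}|h_n(\rho_n\e^{it})|^2\,\mathrm dt\to0.\]
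\item Whp, the left-hand side of \eqref{eq:main} has a zero of modulus at most $d^{-1/2}(1-c\eta_n)$. Hence \eqref{eq:main} fails, for every coupling, when $C$ is replaced by $c$.
\end{enumerate}
\end{theorem}

By Cauchy's formula, (i) implies that $q_n\to F$ uniformly on compact subsets of $D(0,d^{-1/2})$, which is \cite[Theorem 2.3]{coste} for $d>1$. It also shows that $q_n/F\to1$ in measure on the circle of radius $\rho_n$.

\subsection{Eigenvalue asymptotics}

Part (ii) above comes from the following two-sided estimate.

\begin{theorem}\label{thm:eig}
Let $d>1$. There are constants $0<c<C$ such that, whp,
\[\sqrt d+c\eta_n\le|\lambda_i|\le\sqrt d+C\eta_n\qquad\text{for all }2\le i\le n^c.\]
\end{theorem}

\section{Results in the denser regime}

We now let $d=d_n$ depend on $n$. We keep the notation \eqref{eq:W} and assume that, for a fixed $d_0>1$,
\begin{equation}\tag{H}\label{H}
d_0\le d_n\le n/2.
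\end{equation}
Let $(N_k)$ be independent standard real Gaussian variables and let $G(z)=\exp(-\sum_{k\ge1}N_kz^k/\sqrt k)$.

\begin{theorem}\label{thm:traces_g}
Assume \eqref{H} and $d_n\to\infty$. If $K_1=o(\sqrt n)$, there are couplings of $A_n$ and $(N_k)$ for which \eqref{eq:traces} holds with $x_k=\sqrt kN_k+\mathbf 1_{k\text{ even}}$.
\end{theorem}

\begin{theorem}\label{thm:main_g}
Assume \eqref{H} and $d_n\to\infty$. There are a constant $C$ and couplings of $A_n$ and $G$ such that, whp,
\[\frac{q_n(z/\sigma)}{1-\lambda_1z/\sigma}=\sqrt{1-z^2}\,G(z)\,\e^{h_n(z)}\qquad\text{for all }|z|\le1-C\eta_n,\]
where $h_n$ is analytic and $\int_0^{2\pi}|h_n((1-C\eta_n)\e^{it})|^2\mathrm dt\to0$ in probability.
\end{theorem}

The corresponding statement in \cite{coste} concerns compact subsets of the unit disk and requires $d_n=n^{o(1)}$. The next theorem shows that our radius is again optimal up to the constant. It contains Theorem \ref{thm:eig}, because $\sigma=\sqrt d+O(1/n)$ when $d$ is fixed.

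\begin{theorem}\label{thm:eig_g}
Assume \eqref{H}. There are constants $0<c<C$, depending only on $d_0$, such that whp
\[1+c\eta_n\le|\lambda_i|/\sigma\le1+C\eta_n\qquad\text{for all }2\le i\le n^c.\]
\end{theorem}

\subsection*{Plan of the paper}

Section \ref{sec:related} discusses earlier work. Section \ref{sec:flows} contains the counting estimate behind our moment computations. In Section \ref{sec:main} we construct the approximate inverse, prove the upper bound on $|\lambda_2|$, and deduce Theorems \ref{thm:main}(i) and \ref{thm:main_g} from the trace asymptotics. The lower bound on the eigenvalues, and with it Theorem \ref{thm:main}(ii), is proved in Section \ref{sec:lower}. The trace asymptotics are proved in Section \ref{sec:traces}.

\section{Related work and comments}\label{sec:related}

\paragraph{The reverse characteristic polynomial.} The approach of \cite{coste} comes from Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{bcg}. It was adapted to sums of permutation matrices in \cite{clz}. It combines tightness with the convergence of finitely many traces, so it applies at a fixed distance from the edge. Mohanty and Rajaraman \cite{mr} obtain non-asymptotic bounds on the spectral radius, sharp up to a constant factor, from Jensen's formula. They also remark that one may multiply the determinant by an auxiliary function.

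\paragraph{The edge at bounded degree.} The closest results to Theorem \ref{thm:eig} are the upper bound of \cite{bcn,coste} and the lower bound of \cite{cz}, which together give $|\lambda_2|\to\sqrt d$. The paper \cite{cz} also finds a positive proportion of eigenvalues outside every smaller disk, which our theorem does not imply. First-order lower bounds for related models follow from \cite{mck,bz,hh}. We are not aware of an earlier polynomial rate for $|\lambda_2|-\sqrt d$ at fixed $d$, in either direction. Our proofs use neither the limiting spectral law nor estimates on singular values.

\paragraph{The edge of denser matrices.} For Ginibre matrices the spectral radius is $1+(\frac12+o(1))\eta_n$, with Gumbel fluctuations \cite{rider}, and this is universal for a large class of dense iid matrices \cite{cex}. Upper bounds with errors $n^{-1/2+\varepsilon}$ and $n^{-1/2}(\log n)^{1+\varepsilon}$ for flat variance profiles are in \cite{aek} and \cite{han}. For Erd\H{o}s--R\'enyi digraphs with $d\ge n^\varepsilon$, He \cite{he} proved edge universality and rigidity at the scale $n^{-1/2+o(1)}$. The main interest of Theorem \ref{thm:eig_g} is therefore in the range $d=n^{o(1)}$.

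\paragraph{Origin of the tools.} Locating zeros with a truncated inverse is the mollifier method of Bohr, Landau and Selberg for the zeta function \cite[Chapter IX]{titchmarsh}. Discarding monomials with large coefficients plays the role of the removal of tangles by Friedman and Bordenave \cite{friedman,bordenave}. Counting graphs after suppressing their vertices of degree two is classical; see \cite{fs} for its use at the edge of Hermitian matrices. The use of martingale embeddings for Wasserstein bounds in high dimension is inspired by \cite{emz}, and completing a quadratic variation to a deterministic value is a standard device in martingale limit theory. The switchings of Euler circuits in Lemma \ref{lem:chord} go back to Kotzig.

\paragraph{What remains open.} Our constants $c$ and $C$ do not match, and we do not identify the fluctuations of $|\lambda_2|$. On the boundary circle of Theorem \ref{thm:main}, we control $h_n$ in quadratic mean and not uniformly.

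\section{General facts about flows}\label{sec:flows}

From now on \eqref{H} holds and $n$ is large. The letters $c,C$ denote positive constants, which may depend on $d_0$ and change from line to line. We write $(n)_k=n(n-1)\cdots(n-k+1)$. With $\theta=d_0^{-1/4}<1$ we have $|W_e|\le\sigma^{-1}\le\theta$ for every $e\in[n]^2$, so
\begin{equation}\label{eq:mom}
\E W_e=0,\qquad\E W_e^2=\frac1n,\qquad\E|W_e|^j\le\frac{\sigma^{2-j}}{n}\le\frac{\theta^{j-2}}{n}\quad(j\ge2).
\end{equation}

\subsection{Notations}

A \emph{flow} $m$ assigns a multiplicity $m(e)\in\{0,1,2,\dots\}$ to every directed edge $e\in[n]^2$, in such a way that the total multiplicity entering each vertex $x$ equals the total multiplicity $m(x)$ leaving it. We identify a directed cycle $\gamma$ without repeated vertices with the flow equal to $1$ on its edges. For a matrix $B$ we write $B^m=\prod_eB_e^{m(e)}$.

For one estimate we need flows with up to four \emph{ghosts}. These are additional numbered edges of multiplicity $1$, possibly parallel to other edges. They count in the conservation law and in the parameters below, but not in $B^m$. The other edges are \emph{ordinary}. Flows have no ghosts unless we say so.

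The size $|m|$ is the sum of the multiplicities. The support of $m$ is a digraph with $v(m)$ vertices and $e(m)$ edges, and $s(m)=e(m)-v(m)$ is its \emph{excess}. The degree of a vertex is the number of edge-ends at this vertex in the support. A vertex of degree at least $3$ is a \emph{node}. A component without nodes is a cycle, which we call \emph{isolated}. The other components split into \emph{strands}: directed paths from a node to a node whose inner vertices have degree $2$. The multiplicity is constant along each strand and each isolated cycle.

Let $\Pi(m)$ be the product of $1+\text{multiplicity}$ over all strands and isolated cycles, and let $\nu(m)$ be the number of subflows $m'\le m$, with or without ghosts. Then $\nu$ is increasing in $m$ and $\nu\le\Pi$. For a flow without ghosts, put
\[\chi(m)=\prod_x\frac{m(x)!}{\prod_ym(x,y)!},\qquad\Lambda=n^{1/100}.\]
We say that $m$ is \emph{tame} if $\chi(m)\le\Lambda$, and \emph{wild} otherwise. Since $\chi$ is increasing, a flow with a wild subflow is wild. We say that $m$ is \emph{resonant} if it has two distinct subflows of the same size.

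A nonzero flow, possibly with ghosts, is \emph{reduced} if it has no isolated cycle, the ordinary edges of its support have multiplicity at least $2$, and both ends of each ghost are nodes. Let $\FF(H)$ be the set of reduced flows of size at most $H$. A strand or an edge-end is \emph{thin} if its multiplicity is $2$, and \emph{thick} if it is larger. For reduced $m$ we set
\[\delta(m)=2s(m)-\#\{\text{thin strands}\},\qquad\Delta(m)=\sum_{e\text{ ordinary},\ m(e)>0}(m(e)-2).\]

\subsection{Counting reduced flows}

\begin{lemma}\label{lem:structure}
Let $m$ be reduced.
\begin{enumerate}[(i)]
\item $\delta(m)\ge0$. If $\delta(m)=0$, each node has either two thin ends on each side (incoming and outgoing), or two thin ends on one side and one end of multiplicity $4$ on the other.
\item If $m$ has four ghosts, then $\delta(m)\ge2$.
\item If $m$ has no ghosts and $\delta(m)\le1$, then $\chi(m)\le\Pi(m)^{16}$.
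\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_x$ be the number of ends at the node $x$ that are not thin. Since $2s(m)=\sum_x(\deg x-2)$,
\[\delta(m)=\sum_{x\text{ node}}\delta_x,\qquad\delta_x=\tfrac12(\deg x-4+h_x).\]
If $\deg x=3$ and two ends are thin, the conservation law forces them to be on the same side and the third end to have multiplicity $4$. This proves (i). It also shows that a node having an end of multiplicity outside $\{2,4\}$ satisfies $\delta_x\ge\max(1/2,h_x/4)$. Four ghosts have eight such ends, which gives (ii).

For (iii), suppose that two strands of multiplicity greater than $4$ leave a node $x$. Then $\delta_x\ge1$, because $h_x\ge2$, and $h_x=3$ if $\deg x=3$. If one of these strands ends at another node, that node contributes at least $1/2$. Otherwise $h_x\ge4$ and $\delta_x\ge2$. Both cases contradict $\delta(m)\le1$. Moreover $\deg x\le6$, so at most five edges leave $x$. Their multiplicities, the largest excepted, thus sum to at most $16$. The factor of $x$ in $\chi(m)$ is then at most $m(x)^{16}$, and $\prod_{x\text{ node}}m(x)\le\Pi(m)$.
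\end{proof}

For $\alpha\ge0$ define the weight $w_\alpha(m)=\Pi(m)^\alpha n^{-e(m)}\theta^{\Delta(m)/2}$, and put $w=w_{40}$.

\begin{prop}\label{prop:count}
There is a constant $C_0$ such that, with $\Phi(H)=\e^{C_0H^2/n}-1$, the following sums over $\FF(H)$ satisfy, for every integer $H\ge1$ and $i\in\{0,1,2\}$,
\[\sum_{\delta(m)\ge i}w(m)\le\frac{\Phi(H)}{H^i},\qquad\sum_{m\text{ resonant}}w(m)\le\frac{\Phi(H)}{H},\qquad\sum_{m\text{ wild}}w(m)\le\Big(\frac1{H^2}+\frac1n\Big)\Phi(H).\]
\end{prop}

\begin{proof}
We prove the first bound for every fixed $\alpha$, with a constant depending on $\alpha$. A reduced flow of excess $s$ has $1\le s\le H$. It has $a\le2s$ nodes and $a+s$ strands. Number the nodes and the strands; each flow has $a!(a+s)!$ distinct numberings. There are at most $a^{2(a+s)}$ ways to attach the strands to the nodes, and
\[\frac{a^{2(a+s)}}{a!(a+s)!}\le\e^{5s}(2s)^s.\]
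There are at most $6^{3s}$ ways to declare each strand thin, thick, or one of the ghosts. Once all the lengths are chosen, there are at most $n^{v(m)}$ ways to place the vertices in $[n]$, and $n^{v(m)-e(m)}=n^{-s}$. Summing over the multiplicity and the length of a thick strand gives the factor
\[\sum_{j\ge3}\sum_{\ell\ge1}(j+1)^\alpha\theta^{(j-2)\ell/2}\le C.\]
Every other strand contributes at most $3^\alpha$ to $\Pi^\alpha$. If $\delta(m)\ge i$ there are $j\le2s-i$ thin strands, and their lengths can be chosen in at most
\[\binom Hj\le\frac{H^j}{j!}\le\e^s(H/s)^j\le\e^s(H/s)^{2s-i}\]
ways. The total weight for excess $s$ is therefore at most $H^{-i}(CH^2/(sn))^s\le H^{-i}(CH^2/n)^s/s!$. Summing over $s\ge1$ gives the first bound.

For the second bound it remains to consider resonant flows with $\delta(m)=0$. Their multiplicities are at most $4$, so the values of the two subflows on the strands can be chosen in at most $25^{3s}$ ways. By Lemma \ref{lem:structure}(i), a subflow is determined by its values on the thin strands. The two subflows therefore differ on some thin strand, and the equality of their sizes determines the length of that strand from the other lengths. Only $2s-1$ thin lengths are free, and the computation above applies with $i=1$.

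Finally, if $m$ is wild and $\delta(m)\le1$, Lemma \ref{lem:structure}(iii) gives $n<\chi(m)^{100}\le\Pi(m)^{1600}$. Hence $w(m)\le w_{1640}(m)/n$, and the third bound follows from the first.
\end{proof}

We fix $\kappa\in(0,1)$ so small that
\[K=\lfloor\kappa\sqrt{n\log n}\rfloor\qquad\text{satisfies}\qquad\Phi(5K)\le\Lambda.\]
In $\FF(5K)$, the total weight is then at most
\begin{equation}\label{eq:budget}
\begin{cases}\Lambda&\text{for all flows},\\ \Lambda/K&\text{for resonant flows, and for flows with }\delta\ge1,\\ 2\Lambda/n&\text{for wild flows, and for flows with four ghosts}.\end{cases}
\end{equation}

These bounds will always be used as follows. Let $m_1,\dots,m_j$, with $j\le4$, be nonzero flows without isolated cycles, and let $m$ be their sum. Then $m$ has no isolated cycle either. By \eqref{eq:mom}, either $\E W^m=0$, or $m$ is reduced and
\begin{equation}\label{eq:principle}
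|\E W^m|\le n^{-e(m)}\theta^{\Delta(m)}\le\Pi(m)^{-40}w(m).
\end{equation}
A given $m$ comes from at most $\nu(m)^{j-1}$ tuples $(m_1,\dots,m_j)$.

\section{Proof of Theorems \ref{thm:main}(i) and \ref{thm:main_g}}\label{sec:main}

\subsection{An approximate inverse of the determinant}

Let $u=n^{-1/2}(1,\dots,1)^\top$. For an $n\times n$ matrix $B$, consider the formal power series
\[D(z)=\det(I-zB),\qquad T(z)=-\frac{zD'(z)}{D(z)}=\sum_{k\ge1}\tr(B^k)z^k,\qquad g(z)=u^\top(I-zB)^{-1}u.\]
The determinant is the sum of $\pm B^mz^{|m|}$ over the unions $m$ of vertex-disjoint cycles. The cofactor $D(z)(I-zB)^{-1}_{ij}$ is a similar signed sum over the vertex-disjoint unions of a self-avoiding path from $i$ to $j$ and of cycles. MacMahon's master theorem \cite{macmahon} and the expansion of traces give
\begin{equation}\label{eq:macmahon}
\frac1{D(z)}=\sum_m\chi(m)B^mz^{|m|},\qquad-\log D(z)=\sum_{m\ne0}b(m)B^mz^{|m|}.
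\end{equation}
Both sums are over flows, and $|m|b(m)$ is the number of rooted closed walks that cross each edge $e$ exactly $m(e)$ times. In particular $b(m)=0$ unless $m$ is connected. The first series is the exponential of the second, so $0\le b(m)\le\chi(m)$.

We keep only the tame flows:
\[M(z)=\sum_{m\text{ tame}}\chi(m)B^mz^{|m|},\qquad L_k(B)=\sum_{m\text{ tame},\,|m|=k}b(m)B^m,\qquad\widetilde T(z)=\sum_{k\ge1}kL_k(B)z^k.\]
The three series that we need to bound are
\[R=DM-1,\qquad S=DM(T-\widetilde T),\qquad V=DM(g-1).\]

\begin{lemma}\label{lem:coeff}
Regard the entries of $B$ as indeterminates.
\begin{enumerate}[(i)]
\item The monomials $B^m$ appearing in $R$ or $S$ correspond to wild flows without isolated cycles. Their coefficients are bounded in modulus by $\Lambda\nu(m)$ and $2|m|\Lambda^2\nu(m)^2$ respectively.
\item $V$ is a sum of terms $B^mz^{|m|-1}$ over flows with one ghost, with coefficients bounded in modulus by $\Lambda\nu(m)/n$. In these flows each end of the ghost touches an ordinary edge, and there is no isolated cycle of ordinary edges.
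\end{enumerate}
\end{lemma}

\begin{proof}
Both $D^{-1}-M$ and $T-\widetilde T$ contain only wild flows. The same is then true of $R=-D(D^{-1}-M)$ and of $S$. The bounds in (i) follow by expanding $DM$ and $S=-zD'M-DM\widetilde T$.

Suppose that $m$ has an isolated cycle $\gamma$. To compute the coefficient of $B^m$, we may set to zero all the entries outside the support of $m$. Put $\omega=z^{|\gamma|}B^\gamma$. Then $D=(1-\omega)D_0$, where $D_0$ does not involve the entries on $\gamma$. Adding a multiple of $\gamma$ to a flow disjoint from $\gamma$ does not change $\chi$, so likewise $M=(1-\omega)^{-1}M_0$. Hence $DM$ does not involve the entries on $\gamma$. Neither does $T-\widetilde T$, which contains only connected wild flows. The coefficient of $B^m$ in $R$ and in $S$ is therefore zero.

For (ii), write $V=n^{-1}\sum_{i,j}MD\,((I-zB)^{-1}_{ij}-\mathbf 1_{i=j})$, and add the ghost $(j,i)$ to the monomials of the term $(i,j)$. This produces flows. The coefficients of $D\,((I-zB)^{-1}_{ij}-\mathbf 1_{i=j})$ lie in $\{0,\pm1\}$, which gives the bound. Isolated cycles of ordinary edges avoid $i$ and $j$, and they cancel as above. If $i\ne j$, both vertices touch an ordinary edge by conservation. If $i=j$ touches no ordinary edge, then $(I-zB)^{-1}_{ii}-1$ vanishes after restriction to the support.
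\end{proof}

For a series $f=\sum f_kz^k$ we write $f_{\le K}=\sum_{k\le K}f_kz^k$ and $\|f\|_1=\sum|f_k|$. Unless stated otherwise, the series above are taken at $B=W$. We shall also need the matrix $U$ with entries $U_e=W_e^2$.

Distinct square-free monomials in the $W_e$ are orthogonal. There are $(n)_k$ unions of disjoint cycles with $k$ edges. There are $k(n)_{k+1}$ disjoint unions of a nontrivial path and of cycles with $k$ edges in total. The diagonal terms contribute $-kD_k/n$ to the $k$-th coefficient of $D(g-1)$. Consequently, for $k\le n$,
\begin{equation}\label{eq:Dk}
\E D_k^2\le1,\qquad\E\big[(D(g-1))_k^2\big]\le\frac{k^2}{n^2}+\frac kn\le\frac{2k}n.
\end{equation}
Both polynomials have degree at most $n$.

\begin{lemma}\label{lem:errors}
Whp,
\begin{equation}\label{eq:errors}
\|R_{\le K}\|_1\le\tfrac14,\qquad\sup_{|z|\le1}|V_{\le K}(z)|\le n^{-1/10},\qquad\|D\|_1,\ \|D(g-1)\|_1,\ \|M_{\le K}\|_1\le n^2.
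\end{equation}
Moreover, for both $B=W$ and $B=U$, whp
\begin{equation}\label{eq:tame}
\sum_{k\le K}\big(\tr(B^k)/k-L_k(B)\big)^2\le n^{-9/10}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The series $R$ and $S$.} By Lemma \ref{lem:coeff}(i), \eqref{eq:budget} and \eqref{eq:principle},
\[\E\sum_{1\le k\le K}R_k^2\le\frac{2\Lambda^3}n,\qquad\E\sum_{1\le k\le K}\frac{S_k^2}{k^2}\le\frac{8\Lambda^5}n.\]
Thus $\E\|R_{\le K}\|_1^2\le2K\Lambda^3/n\to0$. When $B=U$ we use first moments instead. We have $U^m=W^{2m}\ge0$, and $2m$ is reduced and wild for each $m$ that appears. So $\E\|R_{\le K}\|_1\le2\Lambda^2/n$ and $\E\sum_{k\le K}|S_k|/k\le4\Lambda^3/n$.

In both cases $T-\widetilde T=S/(1+R)$, and $\|((1+R)^{-1})_{\le K}\|_1\le2$ as soon as $\|R_{\le K}\|_1\le1/4$. On series without constant term, multiplication by $z$ decreases the seminorm $(\sum_{k\le K}|f_k|^2/k^2)^{1/2}$. The left-hand side of \eqref{eq:tame} is therefore whp at most $4\sum_{k\le K}S_k^2/k^2$, and Markov's inequality gives \eqref{eq:tame}.

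\emph{The series $V$.} Expand $\E|V_{\le K}(z)|^4$ for $|z|=1$. Each nonzero term corresponds to a flow with four ghosts, of size at most $4K+4$, whose ordinary edges have multiplicity at least $2$. Each end of a ghost touches such an edge, so by conservation it cannot have degree $2$. The flow is therefore reduced. The four factors $1/n$ account for the ghosts in $n^{-e(m)}$, and \eqref{eq:budget} gives $\E|V_{\le K}(z)|^4\le2\Lambda^5/n$. Applying the Cauchy--Schwarz inequality to the coefficients of $V_{\le K}^2$, and then Parseval's identity, we get
\[\E\sup_{|z|\le1}|V_{\le K}(z)|^4\le(2K+1)\frac{2\Lambda^5}n=o(n^{-4/10}).\]

\emph{The polynomial bounds.} The first two follow from \eqref{eq:Dk}. A flow contributing to $\E M_k^2$, for $k\le K$, is the disjoint union of an element of $\FF(2K)\cup\{0\}$ and of isolated cycles with multiplicities $j\ge2$. There are at most $n^\ell/\ell$ cycles of length $\ell$, so
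\[\E M_k^2\le\Lambda^2(1+\Lambda)\exp\Big(\sum_{\ell\le K}\frac1\ell\sum_{j\ge2}(j+1)\theta^{(j-2)\ell}\Big)\le C\Lambda^3K^3.\]
Hence $\E\|M_{\le K}\|_1=o(n^2)$.
\end{proof}

\subsection{The zero-free disk}

Set
\[r=1-\frac{5\log n}K=1-\Big(\frac5\kappa+o(1)\Big)\eta_n,\qquad\hat q(z)=\prod_{i\ge2}(1-z\lambda_i/\sigma).\]

\begin{prop}\label{prop:zerofree}
Whp the following hold.
\begin{enumerate}[(i)]
\item On $|z|\le r$, $D$ has no zero, $|g-1|\le4n^{-1/10}$, and $\hat q=D\e^\phi$, where $\phi$ is analytic, $\phi(0)=0$ and $|\phi|\le Cn^{-1/10}$.
\item $\lambda_1=d(1+O(n^{-1/10}))$ and $|\lambda_2|<\sigma/r$.
\item $|\hat q|\ge n^{-3}$ on $|z|\le r$, and $|\hat q|\le n^3$ on $|z|\le1$.
\end{enumerate}
\end{prop}

Part (ii) is the upper bound in Theorem \ref{thm:eig_g}.

\begin{proof}
Assume \eqref{eq:errors}. The polynomials $DM_{\le K}$ and $D(g-1)M_{\le K}$ agree with $1+R$ and $V$ up to degree $K$. On $|z|\le r$, their remaining terms contribute at most $n^4r^K\le1/n$. On this disk we therefore have
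\[|DM_{\le K}-1|\le\tfrac12,\qquad|DM_{\le K}(g-1)|\le2n^{-1/10}.\]
It follows that $|D|\ge1/(2n^2)$ and $|g-1|\le4n^{-1/10}$.

Put $\mu=d/\sigma\ge\sqrt{d_0}$. Since $A_n/\sigma=W+\mu uu^\top$,
\begin{equation}\label{eq:rankone}
q_n(z/\sigma)=D(z)(1-\mu zg(z)).
\end{equation}
For $|z|\ge r$ we have $|1-\mu z|\ge c\mu$. By Rouch\'e's theorem, \eqref{eq:rankone} has exactly one zero $z_1$ in $|z|\le r$. Thus $z_1=\sigma/\lambda_1$, and $1/z_1=\mu g(z_1)$ gives (ii). On $|z|=r$, both $1-\mu zg(z)$ and $1-z/z_1$ equal $(1-\mu z)(1+O(n^{-1/10}))$. Their quotient is analytic in the disk, so it is $1+O(n^{-1/10})$ there. This proves (i) and the lower bound in (iii). On $|z|=1$ we have $|q_n(z/\sigma)|\le(1+\mu)|D|+\mu|D(g-1)|\le3\mu n^2$ and $|1-z/z_1|\ge c\mu$, which gives the upper bound.
\end{proof}

\subsection{Conclusion, given the trace asymptotics}

Take $K_1=\lfloor\sqrt n/(\log n)^{1/4}\rfloor$, and use the coupling of Theorem \ref{thm:traces} or \ref{thm:traces_g}. In the first case $\exp(-\sum x_kz^k/k)$ equals $F(z/\sigma)/(1-dz/\sigma)$, by \eqref{eq:F}. In the second it equals $\sqrt{1-z^2}\,G(z)$. By Proposition \ref{prop:zerofree}, whp the logarithm of the ratio between $\hat q$ and this function is
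\[\phi(z)-\sum_{k\ge1}\frac{t_k-x_k}kz^k.\]
For $C$ large we have $\sigma\rho_n\le1-C\eta_n\le r^2$, and quadratic means of analytic functions increase with the radius. It is thus enough to show that $\sum_kr^{4k}(t_k-x_k)^2/k^2\to0$ in probability.

The terms $k\le K_1$ are covered by \eqref{eq:traces}. For the others, note that $K_1(1-r)\ge(\log n)^{1/4}$. Whp $|\log|D||\le4\log n$ on $|z|=r$, and Parseval's identity gives $\sum_kr^{2k}t_k^2/k^2\le32\log^2n$. Hence
\[\sum_{k>K_1}r^{4k}t_k^2/k^2\le32\,r^{2K_1}\log^2n\to0.\]
In both regimes $\E x_k^2\le Ckr^{-2k}$, so
\[\E\sum_{k>K_1}r^{4k}x_k^2/k^2\le\frac{Cr^{2K_1}}{K_1(1-r)}\to0.\]
This proves Theorems \ref{thm:main}(i) and \ref{thm:main_g}. \qed

\subsection{Decomposition of the tame traces}

The following decomposition is used in the next two sections. The connected flows of excess zero are the multiples $i\gamma$ of cycles. They are tame, and $b(i\gamma)=1/i$. Thus $L_k(W)=Z_k+P_k+E_k$, where
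\begin{equation}\label{eq:ZPE}
Z_k=\sum_{|\gamma|=k}W^\gamma,\qquad P_k=\sum_{i|k,\ i\ge2}\frac1i\sum_{|\gamma|=k/i}W^{i\gamma},\qquad E_k=\sum_{\substack{m\text{ tame}\\|m|=k,\ s(m)\ge1}}b(m)W^m.
\end{equation}
The flows contributing to $E_k$ have no isolated cycle. By \eqref{eq:mom},
\begin{equation}\label{eq:cycles}
\E Z_kZ_l=\mathbf 1_{k=l}\frac{(n)_k}{kn^k},\qquad\frac1i\sum_{|\gamma|=k/i}\E|W^{i\gamma}|\le\frac{\sigma^{-k(i-2)/i}}k\quad(i\ge2).
\end{equation}

\section{Proof of Theorem \ref{thm:eig_g}: the lower bound}\label{sec:lower}

Let $K_2=\lfloor K/100\rfloor$, let $\II$ be the set of integers in $[K_2/2,K_2]$, and let $y=K_2^2/n$. Note that $y$ is of order $\log n$. At these lengths the traces are much larger than the Gaussian prediction $t_k^2\approx k$.

\begin{prop}\label{prop:large}
There is $c_1\in(0,1)$ such that whp $\sum_{k\in\II}t_k^2/k^2\ge n^{c_1}$.
\end{prop}

\subsection{From large traces to eigenvalues}

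We first deduce the theorem, working on the events of Propositions \ref{prop:zerofree} and \ref{prop:large}. Let $\varepsilon=c_1/4$, $r_1=1-\varepsilon\eta_n$ and $r_2=1-2\varepsilon\eta_n>r$. Let $z_2,\dots,z_{J+1}$ be the zeros of $\hat q$ in $|z|<r_1$, with multiplicity. They satisfy $|z_i|>r$. Put $f(z)=\hat q(z)/\prod_i(1-z/z_i)$.

Each factor $|1-z/z_i|$ is at least $1/n$ on $|z|=1$ and at most $2$ on $|z|=r$. The function $(J+3)\log n-\log|f|$ is therefore nonnegative and harmonic on $|z|<r_1$, and at most $2(J+3)\log n$ on $|z|=r$. The ratio $(r_1-r)/(r_1-r_2)$ is bounded, so the points $r\e^{it}$ and $r_2\e^{it}$ are at bounded hyperbolic distance in $D(0,r_1)$. Harnack's inequality gives
\[\big|\log|f|\big|\le C(J+3)\log n\qquad\text{on }|z|=r_2.\]
Now consider the Taylor coefficients with index in $\II$ of
\[\log D=\log f+\sum_i\log(1-z/z_i)-\phi.\]
By Parseval's identity and $r_2^{-K_2}\le n^\varepsilon$, those of $\log f$ have Euclidean norm at most $C(J+3)n^\varepsilon\log n$. Since $r^{-K_2}=n^{1/20+o(1)}$, those of $\phi$ and of each $\log(1-z/z_i)$ have norm at most $1$. Hence
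\[n^{c_1/2}\le C(J+3)n^{c_1/4}\log n,\]
and $J\ge n^{c_1/5}$. Each $z_i$ gives an eigenvalue of modulus greater than $\sigma/r_1\ge\sigma(1+\varepsilon\eta_n)$. This proves Theorems \ref{thm:eig_g}, \ref{thm:eig} and \ref{thm:main}(ii). \qed

\subsection{Euler circuits}

Let $\pi$ be a pairing of $\mathbb Z/2s\mathbb Z$, that is, an involution without fixed points. Let $\mathsf G_\pi$ be the connected directed multigraph with edge set $\mathbb Z/2s\mathbb Z$ and one vertex for each pair $\{i,\pi(i)\}$, at which the edges $i,\pi(i)$ enter and the edges $i+1,\pi(i)+1$ leave.

\begin{lemma}\label{lem:chord}
The number of pairings $\pi$ for which $\mathsf G_\pi$ has at most $2^{s/4}$ Euler circuits is at most $12^ss^{s/2}$.
\end{lemma}

\begin{proof}
A \emph{routing} chooses at each vertex one of the two bijections from incoming to outgoing edges. It partitions the edges into circuits, and the Euler circuits are the routings with a single circuit. Switching the choice at a vertex merges two circuits if they meet there, and otherwise splits one circuit in two.

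We claim that if two Euler circuits $\mathsf a,\mathsf b$ differ exactly on a set $\mathscr D$ of vertices, then at least $2^{\#\mathscr D/2}$ Euler circuits agree with them outside $\mathscr D$. We argue by induction, the empty case being trivial. Switch $\mathsf a$ at some $x\in\mathscr D$. The two resulting circuits must meet at some $x'\in\mathscr D\setminus\{x\}$, since otherwise the remaining switches leading to $\mathsf b$ could not join them. Switching at $x'$ gives an Euler circuit that differs from $\mathsf b$ exactly on $\mathscr D\setminus\{x,x'\}$. By induction we find $2^{\#\mathscr D/2-1}$ suitable Euler circuits that agree with $\mathsf b$ at $x$. By symmetry as many agree with $\mathsf a$ at $x$, and the claim follows.

The routing $i\mapsto i+1$ is an Euler circuit. Let $f(\pi)$ be the number of circuits of the opposite routing $i\mapsto\pi(i)+1$. By connectedness, $f(\pi)-1$ switches turn the latter into an Euler circuit. The claim then provides $2^{(s-f(\pi)+1)/2}$ Euler circuits, so the pairings in the statement have $f(\pi)>s/2$. The Harer--Zagier formula \cite{hz} states that
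\[\sum_\pi x^{f(\pi)}=(2s-1)!!\sum_{j\ge1}2^{j-1}\binom s{j-1}\binom xj.\]
At $x=s$ this is at most $(2s)^s3^s2^s$. Dividing by $s^{s/2}$ ends the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}

Let $\mathscr T$ be the set of connected tame flows with size in $\II$. We reduce the problem to the nonnegative sum $\sum b(m)^2U^m$. We then show that $\sum b(m)U^m$ is not small, and that it is carried by flows for which $b(m)$ is polynomially large.

\paragraph{Step 1: reduction to the diagonal.} Write $\sum_{k\in\II}E_k^2=Q+Q'$, where
\[Q=\sum_{m\in\mathscr T,\ s(m)\ge1}b(m)^2U^m\]
and $Q'$ collects the pairs $m_1\ne m_2$ of equal size. Every flow in the expansion of $Q'^2$ is resonant, so $\E Q'^2\le\Lambda^5/K\to0$ by \eqref{eq:budget} and \eqref{eq:principle}. By \eqref{eq:cycles}, $\sum_{k\in\II}\E Z_k^2$ and $\sum_{k\in\II}\E|P_k|$ are bounded. With \eqref{eq:tame} we obtain
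\begin{equation}\label{eq:diag}
\Big(\sum_{k\in\II}t_k^2/k^2\Big)^{1/2}\ge\sqrt Q-\OP(1).
\end{equation}

\paragraph{Step 2: the total mass.} We show that for every fixed $a>0$, whp
\begin{equation}\label{eq:mass}
\sum_{m\in\mathscr T}b(m)U^m\ge n^{-a}.
\end{equation}
By \eqref{eq:Dk}, $\sup_{|z|\le\theta^{1/4}}|D|=\OP(1)$. Since $D(0)=1$ and $D$ has whp no zero in this disk, Harnack's inequality gives $\sup_{|z|\le\theta^{1/2}}1/|D|=\OP(1)$. Using \eqref{eq:Dk} again, we get $\sup_{|z|\le\theta^{1/2}}|g-1|=\OP(n^{-1/2})$.

The entries of $A_n$ are $0$ or $1$, so $U=uu^\top+\beta W$ with $\beta=(1-2d/n)/\sigma\in[0,\theta]$. Hence
\[\det(I-zU)=D(\beta z)(1-zg(\beta z)).\]
By Rouch\'e's theorem on $|z|\le\theta^{-1/2}$, whp $U$ has one real eigenvalue $1+\OP(n^{-1/2})$, and all the others have modulus at most $\theta^{1/2}$. It follows that $\sum_{k\in\II}\tr(U^k)/k\ge\exp(-\OP(\sqrt{\log n}))$. By \eqref{eq:tame} and the Cauchy--Schwarz inequality, this sum differs from the left-hand side of \eqref{eq:mass} by at most $n^{-1/10}$ whp. This proves \eqref{eq:mass}.

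\paragraph{Step 3: flows with few Euler circuits.} Let $b_0=2^{\varepsilon y/4}$. We show that if the constant $\varepsilon>0$ is small enough, then
\begin{equation}\label{eq:light}
\E\sum_{m\in\mathscr T,\ b(m)\le b_0}b(m)U^m\le n^{-c}.
\end{equation}
We use the inequality $(n)_v\le n^v\e^{-v(v-1)/(2n)}$. The multiples of cycles contribute at most
\[\sum_{k\in\II}\Big(\frac{(n)_k}{kn^k}+\theta^k\Big)\le C\e^{-y/8}.\]
For the other flows, $2m$ is reduced. Those with $\delta(2m)\ge1$ contribute at most $\Lambda^2/K$, by \eqref{eq:budget}.

Suppose now that $\delta(2m)=0$ and $s(m)=s\ge1$. By Lemma \ref{lem:structure}(i), $m$ has $2s$ strands of multiplicity $1$. Its other strands have multiplicity $2$, and each of them starts where two simple strands merge and ends where two simple strands separate. Contract each double strand to a point and regard each simple strand as an edge. We get a connected multigraph on $s$ vertices with all in- and out-degrees equal to $2$. Its Euler circuits correspond to the closed walks with flow $m$, up to rotation. Rotations act freely because some edge has multiplicity $1$, so there are exactly $b(m)$ Euler circuits. Numbering the edges along one of them identifies the multigraph with some $\mathsf G_\pi$.

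The flow $m$ is determined by $\pi$, the $2s$ lengths of the simple strands, the $s$ lengths (possibly zero) of the contracted strands, and the positions of its vertices in $[n]$. Let $h$ be the total contracted length and $k=|m|$. Then $e(m)=k-h$ and $v=v(m)=k-h-s$, so $v(v-1)\ge k^2-3k(h+s)$. Since $k^2/(2n)\ge y/8$ and $\e^{3k/(2n)}\le1/\theta$, the sum of $\E U^m$ over the positions of the vertices is at most
\[(n)_v\,n^{-e(m)}\theta^{2h}\le\e^{-y/8}n^{-s}\theta^{h-s}.\]
Summing over the lengths, the flows with a given $\pi$ satisfy
\[\sum\E U^m\le\e^{-y/8}\binom{K_2}{2s}\big(n\theta(1-\theta)\big)^{-s}\le\e^{-y/8}(Cy/s^2)^s.\]
There are at most $(2s)^s$ pairings. If $s>\varepsilon y$, then $b(m)\le b_0\le2^{s/4}$, and Lemma \ref{lem:chord} leaves at most $12^ss^{s/2}$ of them. The remaining contribution to \eqref{eq:light} is thus at most
\[b_0\,\e^{-y/8}\Big(\sum_{1\le s\le\varepsilon y}(Cy/s)^s+\sum_{s>\varepsilon y}(Cy/s^{3/2})^s\Big)\le2^{\varepsilon y/4}\e^{-y/8}\big(y(C/\varepsilon)^{\varepsilon y}+o(1)\big),\]
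where $C$ does not depend on $\varepsilon$. For small $\varepsilon$ this is at most $\e^{-y/16}$, and \eqref{eq:light} follows.

\paragraph{Conclusion.} By \eqref{eq:mass}, \eqref{eq:light} and Markov's inequality, whp the flows of $\mathscr T$ with $b(m)>b_0$ satisfy $\sum b(m)U^m\ge b_0^{-1/2}$. They have positive excess, because $b_0>1$. Hence $Q\ge b_0^{1/2}\ge n^c$, and \eqref{eq:diag} proves the proposition. \qed

\section{Proof of Theorems \ref{thm:traces} and \ref{thm:traces_g}}\label{sec:traces}

We may assume that $n^{1/3}\le K_1=o(\sqrt n)$. Vectors are indexed by $1\le k\le K_1$, and $\xi_{>j}$ denotes $(\xi_k)_{j<k\le K_1}$. For two random vectors we put
\[\dist(\xi,\xi')=\inf\E\min(1,|\xi-\xi'|),\]
where the norm is Euclidean and the infimum is over all couplings. This is a distance between their laws. Let $\mathbf t=(t_k/k)$, $\mathbf x=(x_k/k)$, $\mathbf v=(\mathbf 1_{k\text{ even}}/k)$ and $\zeta=(N_k/\sqrt k)$. We have to prove that $\dist(\mathbf t,\mathbf x)\to0$; a coupling of these vectors extends to the underlying variables by conditioning. Finally, set $\varepsilon_j=\sum_{k>j}\sigma^{-k/3}$.

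\subsection{Reduction to cycle sums}

\begin{lemma}\label{lem:reduction}
For every fixed $j\ge0$, $\dist(\mathbf t_{>j},(Z+\mathbf v)_{>j})\le C\varepsilon_j+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:tame} we may replace $t_k/k$ by $Z_k+P_k+E_k$. In the expansion of $E_k^2$, a pair of flows with sum $m$ has a coefficient at most $\min(\chi(m),\Lambda)^2$. We use Lemma \ref{lem:structure}(iii) when $\delta(m)\le1$ and the bound $\Lambda^2$ otherwise. Proposition \ref{prop:count} gives
\[\sum_{k\le K_1}\E E_k^2\le(1+\Lambda^2K_1^{-2})\Phi(2K_1)\to0.\]
By \eqref{eq:cycles}, the terms $i\ge3$ of $P_k$ have a total $L^1$ norm at most $\sigma^{-k/3}$. For even $k$, the term $i=2$ has mean $1/k+O(k/n)$. Its variance is at most $\sigma^{-k}$ plus the sum of $\E W^{2\gamma+2\gamma'}$ over the pairs of distinct cycles of length $k/2$ that share an edge. These flows are reduced, so their total contribution over $k\le K_1$ is at most $\Phi(2K_1)\to0$.
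\end{proof}

\subsection{Gaussian approximation of the cycle sums}

We write $\|\cdot\|_{\tr}$ for the sum of the singular values.

\begin{lemma}\label{lem:martingale}
Let $\mathsf M$ be a bounded continuous martingale in $\mathbb R^a$ started at $0$, and let $\Sigma$ be a deterministic positive definite matrix. On an extension of the probability space there is a vector $\xi\sim\mathcal N(0,\Sigma)$ such that
\[\E|\mathsf M_\infty-\xi|^2\le\E\|\langle\mathsf M\rangle_\infty-\Sigma\|_{\tr}.\]
\end{lemma}

\begin{proof}
We construct $\mathsf N=\int(I-\mathsf P_t)\,\mathrm d\mathsf M_t$, where $\mathsf P_t$ is the orthogonal projection on $\ker(\Sigma-\langle\mathsf N\rangle_t)$. Start with $\mathsf P=0$, keep $\mathsf P$ fixed until the kernel grows, update it, and repeat. The increments of $\langle\mathsf N\rangle$ vanish on the current kernel, and $\Sigma-\langle\mathsf N\rangle$ stays positive definite on its orthogonal complement until the next update. So the projections increase, there are at most $a$ updates, and $\langle\mathsf N\rangle_t\le\Sigma$ for all $t$.

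Let $\xi=\mathsf N_\infty+(\Sigma-\langle\mathsf N\rangle_\infty)^{1/2}\xi_0$, with $\xi_0$ an independent standard Gaussian vector. For $x\in\mathbb R^a$, the martingale $\exp(ix^\top\mathsf N_t+\frac12x^\top\langle\mathsf N\rangle_tx)$ is bounded. Hence $\E\e^{ix^\top\xi}=\e^{-x^\top\Sigma x/2}$.

Put $\mathsf L=\int\tr(\mathsf P_t\,\mathrm d\langle\mathsf M\rangle_t)$, so that $\tr\langle\mathsf N\rangle_\infty=\tr\langle\mathsf M\rangle_\infty-\mathsf L$. Since the projections are nested,
\[\tr(\mathsf P_\infty\Sigma)=\tr(\mathsf P_\infty\langle\mathsf N\rangle_\infty)=\int\tr\big((\mathsf P_\infty-\mathsf P_t)\,\mathrm d\langle\mathsf M\rangle_t\big)=\tr(\mathsf P_\infty\langle\mathsf M\rangle_\infty)-\mathsf L.\]
By It\^o's isometry,
\[\E|\mathsf M_\infty-\xi|^2=\E\big[\mathsf L+\tr(\Sigma-\langle\mathsf N\rangle_\infty)\big]=\E\,\tr\big((2\mathsf P_\infty-I)(\langle\mathsf M\rangle_\infty-\Sigma)\big).\]
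The matrix $2\mathsf P_\infty-I$ is orthogonal, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:gauss}
For every fixed $j\ge0$, $\dist(Z_{>j},\zeta_{>j})^2\le C\varepsilon_j+CK_1/\sqrt n$.
\end{prop}

\begin{proof}
Order the edges lexicographically. The last edge of a cycle is then the one that leaves its largest vertex. We have $Z_k=\sum_ea_{e,k}W_e$, where $a_{e,k}$ is the sum of $\prod_{e'\in\gamma\setminus e}W_{e'}$ over the $k$-cycles $\gamma$ with last edge $e$. It depends only on the entries preceding $e$.

Realize the $W_e$, in this order, as successive increments of a Brownian motion, each increment being stopped when it hits one of the two possible values of $W_e$. This is Skorokhod's embedding. The durations $\tau_e$ satisfy $\E\tau_e=\E W_e^2$ and $\E\tau_e^2\le4\E W_e^4$, and the pairs $(W_e,\tau_e)$ are independent. The vector $Z_{>j}$ becomes the terminal value of a bounded continuous martingale with quadratic variation
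\[\Gamma_{kl}=\sum_e\tau_ea_{e,k}a_{e,l}.\]
Let $\Sigma=\mathrm{diag}(1/k)_{j<k\le K_1}$. By \eqref{eq:cycles}, $\|\E\Gamma-\Sigma\|_{\tr}\le K_1^2/n$. A symmetric matrix is the sum of the rows of its lower triangle and the columns of its strict upper triangle, each of which has rank at most one. Therefore
\begin{equation}\label{eq:rows}
\E\|\Gamma-\E\Gamma\|_{\tr}\le2\sum_{j<k\le K_1}\Big(\sum_{l\le k}\Var\,\Gamma_{kl}\Big)^{1/2}.
\end{equation}

Write $\Gamma_{kl}=\sum_eW_e^2a_{e,k}a_{e,l}+\sum_e(\tau_e-W_e^2)a_{e,k}a_{e,l}$. The first sum is the sum of $W^{\gamma_1+\gamma_2}$ over the cycles of lengths $k$ and $l$ with the same last edge. The second is a sum of martingale differences, with variance at most $5\sum_e\E[W_e^4a_{e,k}^2a_{e,l}^2]$. Monomials on disjoint sets of edges are independent, and $\E W^{\gamma_1+\gamma_2}\ge0$. Hence
\[\Var\,\Gamma_{kl}\le C\sum|\E W^m|,\qquad m=\gamma_1+\gamma_2+\gamma_3+\gamma_4.\]
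Here the sum is over the quadruples of cycles with $|\gamma_1|=|\gamma_3|=k$ and $|\gamma_2|=|\gamma_4|=l$, such that $m$ is connected, $\gamma_1,\gamma_2$ have the same last edge, and so do $\gamma_3,\gamma_4$.

Quadruples of four equal cycles occur only for $l=k$, and contribute at most $\sigma^{-2k}$. We sum the others over $H\le k<2H$ and $l\le k$, where $H\le K_1$. The nonzero terms have $m\in\FF(8H)$, and $\Phi(8H)\le CH^2/n$. There are two cases.
\begin{itemize}
\item If $\gamma_1\ne\gamma_3$ or $\gamma_2\ne\gamma_4$, then $m$ is resonant. By Proposition \ref{prop:count} these terms contribute at most $CH/n$.
\item Otherwise $m=2\gamma_1+2\gamma_2$ has at least $H$ vertices, and the largest one is the tail of an edge of multiplicity $4$. Among the relabellings of a given such flow by permutations of $[n]$, a proportion at most $\Delta(m)/H$ have this last property. The weights are invariant under relabelling, and $\Delta\theta^\Delta\le C\theta^{\Delta/2}$. These terms therefore contribute at most $C\Phi(8H)/H\le CH/n$.
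\end{itemize}
We apply the Cauchy--Schwarz inequality in each dyadic block. The right-hand side of \eqref{eq:rows} is then at most
\[C\sum_{k>j}\sigma^{-k}+C\sum_{H\le K_1\text{ dyadic}}\sqrt H\sqrt{H/n}\le C\varepsilon_j+CK_1/\sqrt n.\]
Lemma \ref{lem:martingale} ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:traces_g}]
If $d_n\to\infty$, then $\varepsilon_0\to0$ and $\mathbf x=\zeta+\mathbf v$. Apply Lemma \ref{lem:reduction} and Proposition \ref{prop:gauss} with $j=0$.
\end{proof}

\subsection{Joining the short and the long cycles}

When $d$ is fixed the first traces are not Gaussian, and we must check that they decouple from the others.

\begin{lemma}\label{lem:glue}
Let $\xi^n\in\mathbb R^{K_1}$ be random vectors whose finite-dimensional laws converge to those of a sequence $\xi$. Assume that
\begin{equation}\label{eq:tail}
\lim_{j\to\infty}\limsup_{n\to\infty}\dist(\xi^n_{>j},\zeta_{>j})=0.
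\end{equation}
Then, with $\xi$ and $\zeta$ independent, $\lim_{J\to\infty}\limsup_{n\to\infty}\dist(\xi^n,(\xi_{\le J},\zeta_{>J}))=0$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Choose $j$ and, for large $n$, a coupling with $\E\min(1,|\xi^n_{>j}-\zeta_{>j}|)\le\varepsilon$. By tightness there is a function $\hat\xi$ of $\xi^n_{\le j}$ that takes at most $a$ values, with $a$ independent of $n$, and satisfies $\E\min(1,|\hat\xi-\xi^n_{\le j}|)\le\varepsilon$. For $J>j$ put $\Xi=(\hat\xi,\zeta_{j+1},\dots,\zeta_J)$. Then
\[\dist(\xi^n,(\Xi,\zeta_{>J}))\le2\varepsilon,\qquad\dist(\Xi,\xi_{\le J})\le2\varepsilon+o(1).\]
The coordinates of $\zeta$ are independent. By the chain rule, the mutual information between $\Xi$ and $\zeta_{>J}$ is thus at most the entropy of $\hat\xi$, which is at most $\log a$.

Talagrand's inequality \cite{talagrand} states that the squared quadratic Wasserstein distance from a probability measure to the standard Gaussian measure is at most twice its relative entropy. The coordinates of $\zeta_{>J}$ have variance at most $1/J$. We apply the inequality to the conditional law of $\zeta_{>J}$ given $\Xi$, and average over $\Xi$. This shows that $(\Xi,\zeta_{>J})$ is at distance at most $\sqrt{2\log a/J}$ from a pair with the same marginals and independent components. The upper limit in $n$ in the statement is therefore at most $4\varepsilon+\sqrt{2\log a/J}$.
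\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:traces}]
We check that both $\mathbf t$ and $\mathbf x$ satisfy the assumptions of Lemma \ref{lem:glue}, with the same limit $\xi_k=(X_k-d^k)/(kd^{k/2})$. The triangle inequality then gives $\dist(\mathbf t,\mathbf x)\to0$.

Take logarithms in \eqref{eq:rankone} near the origin, where $g\to1$ uniformly in probability. For fixed $k$ this gives $t_k=(\tr A_n^k-d^k)/\sigma^k+o_{\mathbf P}(1)$, so the finite-dimensional convergence of $\mathbf t$ follows from \eqref{eq:coste}. Condition \eqref{eq:tail} follows from Lemma \ref{lem:reduction} and Proposition \ref{prop:gauss}, since $|\mathbf v_{>j}|^2\le1/j$.

We have $\mathbf x_k=(1-d/n)^{-k/2}\xi_k$ and $\E\xi_k^2\le C/k$, so $\E\sum_{k\le K_1}(\mathbf x_k-\xi_k)^2\to0$. Moreover,
\[\xi_k=\frac1{\sqrt k}\,\frac{Y_k-d^k/k}{\sqrt{d^k/k}}+\frac1{kd^{k/2}}\sum_{\ell|k,\ \ell<k}\ell Y_\ell.\]
The second term has second moment $O(1/k^2)$, because $\ell\le k/2$ in the sum. The first terms are independent. By the $L^1$ Berry--Esseen bound, a standardized Poisson variable of mean $\lambda$ can be coupled with a standard Gaussian variable with an $L^1$ error $O(\lambda^{-1/2})$. The first term can thus be coupled with $\zeta_k$ with an $L^1$ error $O(d^{-k/2})$. Both errors are summable, which gives \eqref{eq:tail} for $\mathbf x$.
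\end{proof}

\end{document}
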